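\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Fixed Point Sets and Nonpositive Curvature: \\ Cartan's Theorem without Isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\sub}{\subset}
\newcommand{\pa}{\partial}
\newcommand{\mc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\Sw}{\text{\rm Sw}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary*}{Corollary}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
By Cartan's theorem, a finite group of isometries of a closed nonpositively curved manifold has a fixed point as soon as it lifts to the universal cover. Cappell, Weinberger and Yan asked whether this can fail for non-isometric actions on classical aspherical manifolds. We show that it fails on closed hyperbolic manifolds and on tori for all finite groups outside a narrow class of solvable groups, and that it holds for smooth actions of all cyclic groups. The dividing line is arithmetic: the theorem holds for ${\bb Z}_5\times{\bb Z}_{30}$ and fails for ${\bb Z}_7\times{\bb Z}_{42}$. For actions with the same isotropy representations as the isometric action, we determine exactly the finite groups for which it holds.
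\end{abstract}

\section{Introduction}

E. Cartan proved that a finite group of isometries of a Hadamard manifold fixes a point. For smooth actions on contractible manifolds, Smith theory gives the same conclusion for $p$-groups. On the other hand, Conner and Floyd \cite{cf} found periodic maps of Euclidean space without fixed points, and Oliver \cite{oliver} determined the groups that act on disks without fixed points. This paper is about the intermediate situation, where the action is only smooth, but comes from an action on a closed manifold that admits nonpositive curvature.

The problem is due to Cappell, Weinberger and Yan \cite{cwy}. Let a finite group $G$ act on a closed aspherical manifold whose fundamental group $\pi$ is centerless. A fixed point forces $G\to\text{Out}(\pi)$ to lift to $\text{Aut}(\pi)$, and Cartan's theorem gives the converse for isometries of a nonpositively curved metric. For each $G$ whose order is not a prime power, they showed that the converse fails on a manifold obtained by the Davis reflection trick. They asked whether it can fail on a classical aspherical manifold, such as a hyperbolic one. Weinberger \cite{we} had shown that it cannot fail there for cyclic groups of odd order.

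We show that it can fail. The answer depends on the smallest normal subgroup
\[
H=O^2(G)
\]
whose index is a power of $2$. We say a group has {\em type $(p,n)$} if it is $P\rtimes{\bb Z}_n$, where $P$ is a $p$-group and $p\nmid n$. If $H$ has this type, then conjugation gives a homomorphism from $G$ to $\text{Aut}(H/P)={\bb Z}_n^*$. A group is {\em $q$-hyperelementary} if it has a cyclic normal subgroup whose index is a power of the prime $q$, and {\em hyperelementary} if this holds for some $q$. A {\em pseudo-equivalence} is a $G$-map whose underlying map is a homotopy equivalence. All actions on manifolds are smooth.

\begin{theorem}\label{hyperbolic}
Suppose $G$ is not a hyperelementary group of odd order, and $H$ is not cyclic. If $H$ has type $(p,n)$, suppose also that $-1$ is not in the subgroup of ${\bb Z}_n^*$ generated by $p$ and the image of $G$. Then there is a closed hyperbolic manifold with two $G$-actions, such that
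\begin{enumerate}
\item the first action has no fixed point;
\item the second action is isometric and has a fixed point;
\item the identity is homotopic to a pseudo-equivalence from the first action to the second.
\end{enumerate}
In particular, $G\to\text{\rm Out}(\pi)$ lifts to $\text{\rm Aut}(\pi)$ for the first action. The same holds with a flat torus in place of the hyperbolic manifold.
\end{theorem}

The theorem applies to all the groups found by Oliver, and therefore to all non-solvable groups. It also applies to many groups that always have a fixed point on a disk, such as $A_4\times{\bb Z}_3$, ${\bb Z}_{15}\times{\bb Z}_{15}$ and ${\bb Z}_2\times({\bb Z}_7\rtimes{\bb Z}_3)$.

The hypotheses on $H$ reflect a fixed point theorem.

\begin{theorem}\label{cartan}
Suppose $P$ is normal in $G$, and $G/P={\bb Z}_n\rtimes S$, where $n$ is odd and $S$ is a $2$-group. Suppose one of the following holds.
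\begin{enumerate}
\item $P$ is trivial.
\item $P$ is a Sylow $p$-subgroup, and the subgroup of ${\bb Z}_n^*$ generated by $p$ contains $-1$ and the image of $S$.
\end{enumerate}
Suppose $G$ acts by isometries on a closed nonpositively curved manifold $M$, and $f\colon X\to M$ is a pseudo-equivalence from a closed $G$-manifold. Then $f(X^G)=M^G$. If $f$ is smooth, then almost every fiber of $X^G\to M^G$ has odd Euler characteristic.
\end{theorem}

The first case consists of the groups for which $H$ is cyclic, and includes all cyclic and dihedral groups. By Mostow rigidity and Cartan's theorem, any action on a closed irreducible locally symmetric manifold of noncompact type and dimension $\ge 3$ has a pseudo-equivalence to an isometric action. So for the groups in Theorem \ref{cartan}, the lifting condition implies a fixed point on these manifolds. This extends Weinberger's theorem to periodic diffeomorphisms of every order.

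For large classes of groups, the two theorems are complementary.

\begin{corollary*}
Suppose $G$ has a normal Sylow $2$-subgroup, or has no subgroup of index $2$. Suppose $G$ is not hyperelementary of odd order. Then the lifting condition implies a fixed point for all $G$-actions on closed hyperbolic manifolds of dimension $\ge 3$, if and only if $H$ is cyclic, or $H$ has type $(p,n)$ with $n\mid p^i+1$ for some $i$.
\end{corollary*}

Indeed, if $H$ has type $(p,n)$, then such a $G$ acts trivially on ${\bb Z}_n$ and has a normal Sylow $p$-subgroup. For example, the fixed point must exist for $A_4$, ${\bb Z}_2^4\rtimes{\bb Z}_5$ and ${\bb Z}_5\times{\bb Z}_{30}$. It need not exist for ${\bb Z}_2^3\rtimes{\bb Z}_7$ and ${\bb Z}_7\times{\bb Z}_{42}$. Oliver's number $n_G$, which governs the problem for finite complexes in \cite{cwy}, is $0$ for all five groups.

The pseudo-equivalences in Theorem \ref{hyperbolic} have the following additional property, under which we can decide the problem for every finite group.

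\begin{definition*}
A $G$-map $f\colon X\to M$ between manifolds is {\em locally standard} if $T_xX\cong T_{f(x)}M$ as $G_x$-representations, for every $x\in X$.
\end{definition*}

\begin{theorem}\label{classify}
The following are equivalent for a finite group $G$.
\begin{enumerate}
\item If $G$ acts by isometries on a closed nonpositively curved manifold $M$ with $M^G\ne\emptyset$, and $X\to M$ is a locally standard pseudo-equivalence from a closed $G$-manifold, then $X^G\ne\emptyset$.
\item The same statement holds for flat tori $M$.
\item $G$ is hyperelementary of odd order, or $H$ is cyclic, or $H$ has type $(p,n)$ with $n\mid p^i+1$ for some $i$.
\end{enumerate}
\end{theorem}

\begin{remark}
For unrestricted actions on hyperbolic manifolds, our classification is not complete. A group covered by neither Theorem \ref{hyperbolic} nor Theorem \ref{cartan} is either hyperelementary of odd order, or has $H$ of type $(p,n)$ and nontrivial image in ${\bb Z}_n^*$. We leave these cases open.
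\end{remark}

For odd order, fixed points are detected by the equivariant higher signatures of Rosenberg and Weinberger \cite{rw}. For even order, the contribution of the fixed set to these signatures may vanish. We replace them by a mod $2$ Euler characteristic, which survives on a transverse slice because of Poincar\'e duality. The closest earlier argument is the use of the symmetric signature by Cappell, Weinberger and Yan \cite{first} to treat involutions on rationally acyclic manifolds.

The proof of Theorem \ref{hyperbolic} is by equivariant surgery. The idea of killing its obstructions by the Burnside ring and Dress induction goes back to Dovermann and Petrie \cite{dp}. Laitinen and Morimoto \cite{lm} used it to show that Oliver's groups are exactly those acting on spheres with one fixed point. For these groups, such a sphere times a circle offers a local way of deleting a fixed circle. Our construction is global, and does not use these spheres. Compact examples with boundary, for more general homotopy types, were obtained from \cite{cwy} by Pawa{\l}owski and Pulikowski \cite{pp}.

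Here is the plan of the paper. Section \ref{euler} proves Theorem \ref{cartan}. Sections \ref{finiteness} and \ref{burnside} contain the algebra needed for the construction. In Section \ref{surgery}, we show how the obstructions change when a partially solved surgery problem is composed with a copy of itself. Iterating this proves Theorem \ref{hyperbolic} in Section \ref{empty}. Section \ref{standard} proves Theorem \ref{classify}.

\section{Euler Characteristic of a Slice}
\label{euler}

In this section, $G$ is as in Theorem \ref{cartan}, and $W=G/P=\langle c\rangle\rtimes S$. Let $k={\bb Q}$ in the first case and $k={\bb F}_p$ in the second. Then $|W|$ is invertible in $k$.

For a $kW$-module $A$, let $\epsilon(A)\in{\bb Z}[e^{2\pi i/n}]/2$ be the value at $c$ of its character, or Brauer character. By the hypothesis, the character of any $k\langle c\rangle$-module takes the same value at $c$, at $c^{-1}$, and at the $W$-conjugates of $c$. Therefore $\epsilon$ is unchanged by duality, and also by twisting with any $w\colon W\to\{\pm1\}$. Moreover, $\epsilon$ vanishes on a module induced from a proper subgroup $K$. If $c\notin K$, the character value is $0$. If $c\in K$, the value is a multiple of the even number $[W:K]$.

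We use bounded algebra \cite{cp,pw}. Let $Z$ be a closed invariant subset of an orthogonal representation of $W$. An object of ${\mc A}(Z)$ is a $kW$-module $A=\oplus_{z\in Z}A_z$, such that $gA_z=A_{gz}$, and the total dimension over each bounded set is finite. A morphism is a $kW$-homomorphism that moves supports by a bounded distance. The duality is $\oplus A_z^*$, twisted by an orientation character $w$. We need two facts.
\begin{enumerate}
\item For $Z'\sub Z$, the objects supported within bounded distance of $Z'$ give a Karoubi filtration. So there is a long exact sequence for the nonconnective $K$-theory of ${\mc A}(Z')$, ${\mc A}(Z)$ and their quotient. A finite complex that is contractible in the quotient is equivalent to a finite complex in the idempotent completion of ${\mc A}(Z')$.
\item For trivial actions, $K_i{\mc A}({\bb R}^j)=K_{i-j}(kW)$, and a half space has zero $K$-theory.
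\end{enumerate}

Let $U$ be an orthogonal representation with $U^W=0$, and let ${\mc A}_j$ be the idempotent completion of ${\mc A}(U\times{\bb R}^j)$.

\begin{lemma}\label{bounded}
We have $K_0{\mc A}_j=0$ for $j>0$. There is a duality invariant homomorphism $\epsilon$ on $K_0{\mc A}_0$, such that $\epsilon(\oplus A_z)=\epsilon(A_0)$.
\end{lemma}

\begin{proof}
Triangulate the unit sphere of $U$, so that the stabilizer $W_\tau$ of each simplex $\tau$ fixes $\tau$ pointwise. Then $W_\tau\ne W$. Let $U_r$ be the infinite cone on the $r$-skeleton, with $U_{-1}=0$. The cone on an $r$-simplex and its boundary form a pair bi-Lipschitz equivalent to $({\bb R}^r\times[0,\infty),{\bb R}^r)$. By the two facts,
\[
K_i\bigl({\mc A}(U_r\times{\bb R}^j)/{\mc A}(U_{r-1}\times{\bb R}^j)\bigr)
=\oplus_\tau K_{i-r-j-1}(kW_\tau),
\]
where the sum is over the orbits of $r$-simplices. Semisimple rings have no negative $K$-groups. Therefore the exact sequences give $K_0{\mc A}_j=0$ for $j>0$. They also show that $K_0{\mc A}_0$ is the cokernel of the induction $\oplus K_0(kW_\tau)\to K_0(kW)$, summed over the orbits of vertices. So $\epsilon$ descends to $K_0{\mc A}_0$, and is duality invariant. Finally, $\oplus_{z\ne0}A_z$ is zero in $K_0$, by the Eilenberg swindle for $z\mapsto z+z/|z|$.
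\end{proof}

Let $Y$ be a $k$-oriented $W$-manifold without boundary, with orientation character $w$, and let $h\colon Y\to U\times{\bb R}^l$ be a proper smooth $W$-map. Take an equivariant triangulation whose simplices have uniformly bounded images, and place each simplex at the image of its barycenter. Then $C(Y)=C_*(Y;k)$ is a symmetric Poincar\'e complex in ${\mc A}_l$, well defined up to equivalence. Here the equivariance of chain homotopies and homotopy inverses is obtained by averaging over $W$.

\begin{lemma}\label{slice}
If $C(Y)$ is algebraically null-cobordant in ${\mc A}_l$, then $\chi(Y^W\cap h^{-1}(0,t))$ is even for almost all $t\in{\bb R}^l$.
\end{lemma}

\begin{proof}
For almost all $t$, the map $h$ is transverse to all the subspaces $U\times{\bb R}^j\times\{(t_{j+1},\dots,t_l)\}$. Let $Y_j$ be their preimages. We show by downward induction that $C(Y_j)$ is null-cobordant in ${\mc A}_j$.

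Let $C(Y_j)\to D$ be a null-cobordism, with $j>0$. By $K_0{\mc A}_j=0$, we may assume $D$ is a finite complex in ${\mc A}(U\times{\bb R}^j)$. The hypersurface $Y_{j-1}$ cuts $Y_j$ into $Y^-$ and $Y^+$. Let $D^-$ consist in degree $r$ of the summands whose last coordinate is at most $b_r$. For suitable $b_r$, this is a subcomplex containing the image of $C(Y^-)$. The symmetric structure pushes forward to the pair
\[
C(Y^+,Y_{j-1})\to D/D^-.
\]
Modulo the objects supported near the hyperplane, this is the positive half of the original pair, and is therefore Poincar\'e. Its algebraic boundary \cite[Sections 1.3, 2.1]{ranicki2} is then a Poincar\'e pair of complexes that are contractible away from the hyperplane. So it is equivalent to a Poincar\'e pair in ${\mc A}_{j-1}$. Since the algebraic boundary of $C(Y^+,Y_{j-1})$ is $C(Y_{j-1})$, this is the required null-cobordism.

For $j=0$, a null-cobordism $D$ gives $[C(Y_0)]=[D]\pm[D^*]$ in $K_0{\mc A}_0$. Therefore $\epsilon[C(Y_0)]=0$. On the other hand, the simplices fixed by $W$ are all placed at $0\in U$, and the other simplices placed at $0$ span modules induced from proper subgroups. By Lemma \ref{bounded}, we get $\epsilon[C(Y_0)]=\chi(Y_0^W)$ mod $2$.
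\end{proof}

\begin{proof}[Proof of Theorem \ref{cartan}]
By equivariant approximation and the compactness of $X^G$, it suffices to prove the statement about smooth $f$. Let $E$ be the universal cover of $M$, and let $e\in E$ lie over a point of $M^G$. Lift the $G$-action to $E$ so that it fixes $e$. The pullback $\tilde f\colon\tilde X\to E$ is a $G$-map between contractible manifolds.

The fixed set $\tilde X^P$ is $k$-acyclic by Smith theory. It is $k$-orientable, because either $k={\bb F}_2$ or $P$ has odd order. The centralizer $\pi_P$ of $P$ in $\pi_1M$ acts freely and cocompactly on $\tilde X^P$ and $E^P$. Therefore the mapping cone of $C(\tilde X^P)\to C(E^P)$ is an acyclic finite free $k\pi_P$-complex. It has a $\pi_P$-equivariant contraction, which is bounded over $E^P$. By averaging, it also has a bounded $W$-equivariant contraction. In particular, $\tilde f^P$ is an isomorphism on locally finite homology, and we may choose $k$-orientations that it preserves.

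Write $T_eE^P=U\times{\bb R}^l$, with ${\bb R}^l=T_eE^G$. Since the curvature is nonpositive, $\exp_e^{-1}\colon E^P\to U\times{\bb R}^l$ is an equivariant diffeomorphism that does not increase distances. Therefore $C(\tilde X^P)\to C(E^P)$ is an equivalence of Poincar\'e complexes in ${\mc A}_l$. Now apply Lemma \ref{slice} to $Y=\tilde X^P\sqcup -E^P$. The set $Y^W\cap h^{-1}(0,t)$ is the disjoint union of a point and the fiber of $\tilde X^G\to E^G$ over $\exp_e(t)$. So this fiber has odd Euler characteristic. It is also the fiber of $X^G\to M^G$ over the image of $\exp_e(t)$.
\end{proof}

\section{Finiteness Obstruction}
\label{finiteness}

The results of this section adapt ideas of Swan \cite{swan}, Oliver \cite{oliver}, and Oliver and Petrie \cite{op} to infinite groups. Let $\Delta$ have a torsion free normal subgroup $\pi$ of finite index, and let $R={\bb Z}$ or ${\bb F}_p$. In this section, $q$ denotes a prime that is not invertible in $R$. A {\em permutation module} is a finite sum of modules $R[\Delta/K]$ with $K$ finite.

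Let $f\colon X\to Y$ be a $\Delta$-map between proper cocompact $\Delta$-CW-complexes, and let $C(f)$ be its algebraic mapping cone over $R$. Write $\pi_K$ for the centralizer of $K$ in $\pi$. We consider two conditions.
\begin{itemize}
\item[(S)] For every $q$ and every nontrivial finite $q$-subgroup $Q$, the map $f^Q$ is an ${\bb F}_q$-homology equivalence.
\item[(E)] For every nontrivial finite subgroup $K$, we have $\chi(X^K/\pi_K)=\chi(Y^K/\pi_K)$.
\end{itemize}
A {\em Swan complex} is a two term complex $a\colon R[\Delta/Q]^r\to R[\Delta/Q]^r$, where $Q$ is a nontrivial finite $q$-subgroup, and $a$ is a matrix over $R[N_\Delta Q/Q]$ that is invertible mod $q$. For $R={\bb F}_p$, it is contractible.

\begin{lemma}\label{perfect}
If {\rm (S)} holds, then $C(f)$ is $R\Delta$-chain equivalent to a finite complex of finitely generated projective modules. The same is true for Swan complexes.
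\end{lemma}

\begin{proof}
The property passes to homotopy retracts and to degreewise split extensions. Let $\Delta_q$ be the preimage of a Sylow $q$-subgroup of $\Delta/\pi$. The indices of finitely many $\Delta_q$ generate the unit ideal of $R$. Therefore any complex $C$ is a summand of
\begin{equation}\label{sylow}
\oplus_q R[\Delta/\Delta_q]\otimes C.
\end{equation}
So it is enough to prove the property over each $\Delta_q$.

Assume $\Delta=\Delta_q$. For $Q\ne1$, the cells with isotropy exactly $Q$ give a finite free $R[N_\Delta Q/Q]$-complex $C_Q$. By (S) and downward induction on $|Q|$, it is acyclic mod $q$, and hence contractible mod $q$. The complex $C(f)$ has a finite degreewise split filtration, whose quotients are a free complex and the complexes $B$ induced from the $C_Q$. For $R={\bb F}_q$, each $B$ is contractible. For $R={\bb Z}$, lifting the contraction shows that the identity of $B$ is homotopic to $q\phi$ for a chain map $\phi$. It is then homotopic to $q^s\phi^s$, where $q^s=|\Delta/\pi|$. This map factors through the free complex ${\bb Z}[\Delta/\pi]\otimes B$.

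The argument for $B$ also applies to a Swan complex over $\Delta_q$. Over $\Delta_{q'}$ with $q'\ne q$, the Swan complex is free.
\end{proof}

So under (S) we have a finiteness obstruction $\kappa(f)=[C(f)]\in\tilde K_0(R\Delta)$. Let $\Sw\sub\tilde K_0(R\Delta)$ consist of the classes $[L]-[L']$, such that $L\oplus A\cong L'\oplus A$ for some permutation module $A$. This subgroup is closed under duality, and under tensor product with $R[\Omega]$ for finite $\Delta$-sets $\Omega$.

\begin{lemma}\label{swan}
The group $\Sw$ is generated by the classes of Swan complexes. In particular, $\Sw=0$ for $R={\bb F}_p$. If {\rm (S)} and {\rm (E)} hold, then $\kappa(f)\in\Sw$.
\end{lemma}

\begin{proof}
By (E) and downward induction on $|K|$, the alternating number of summands $R[\Delta/K]$ in $C(f)$ is zero for each $K\ne1$. Chain equivalent complexes have the same Euler characteristic in the Grothendieck group of summands of permutation modules. This gives $\kappa(f)\in\Sw$. For the same reason, the classes of Swan complexes are in $\Sw$.

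Conversely, let $L\oplus A\cong L'\oplus A$, and $x=[L]-[L']\in K_0(R\Delta)$. By \eqref{sylow}, we may assume that the stabilizers in $A$ are $q$-groups, for various $q$. Let ${\mc F}$ be the family of their subconjugates, and let ${\mc B}$ be the category of summands of permutation modules with stabilizers in ${\mc F}$. Then $x=0$ in $K_0{\mc B}$. Remove the conjugates of a maximal $Q\ne1$ from ${\mc F}$, and let ${\mc B}'$ be the resulting category. By induction, it suffices to show that $x$ equals the class of a Swan complex in $K_0{\mc B}'$.

We have an isomorphism $\phi\colon L\oplus B\oplus T\to L'\oplus B\oplus T$, with $B\in{\mc B}'$ and $T=R[\Delta/Q]^r$. The endomorphisms of $R[\Delta/Q]$ have a basis of double cosets $QgQ$. For $g\notin N_\Delta Q$, the basis element factors through $R[\Delta/(Q\cap gQg^{-1})]\in{\mc B}'$. Therefore the component $T\to T$ of $\phi$ is $a+uv$, where $a$ is a matrix over $R[N_\Delta Q/Q]$, and $uv$ factors through an object of ${\mc B}'$. The Brauer quotient at $Q$ is an additive functor that sends $R[\Omega]$ to ${\bb F}_q[\Omega^Q]$. It kills ${\mc B}'$, and shows that $a$ is invertible mod $q$.

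If the cone of a map is equivalent to a finite complex in ${\mc B}'$, call its class in $K_0{\mc B}'$ the index of the map. The index is additive under composition. Since $a+uv$ is the composition of $\phi$ with an inclusion and a projection, it has index $x$. The matrices
\[
\begin{pmatrix}a+uv&0\\0&1\end{pmatrix},\quad
\begin{pmatrix}a&-u\\v&1\end{pmatrix}
\]
differ by elementary operations. Composing the second with an inclusion and a projection, whose indices cancel, we find that $a$ also has index $x$.
\end{proof}

\section{Burnside Ring}
\label{burnside}

From here through Section \ref{empty}, we assume that $G$ is not hyperelementary of odd order, and $H$ is not cyclic. Then $|G|$ is not a prime power. Let $G_0$ be a subgroup of index $2$ if there is one, and $G_0=G$ otherwise.

For an element $\beta=[A_+]-[A_-]$ of the Burnside ring $A(G)$, write
\[
\beta(K)=|A_+^K|-|A_-^K|,\quad
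\beta^K=[A_+^K]-[A_-^K]\in A(N_GK/K).
\]
We call $\beta$ {\em admissible} if
\begin{enumerate}
\item $\beta(G)=0$;
\item $\beta(K)=1$ for every cyclic $K\sub G_0$;
\item $\beta(K)$ is odd for every $K$ that does not contain $H$.
\end{enumerate}
We then always choose $A_\pm$ without $G$-fixed points. The powers of $\beta$ are admissible. By $\beta(1)=1$, we have $\beta(P)=1$ mod $p$ for $p$-subgroups $P$.

\begin{lemma}\label{exist}
There is an admissible element.
\end{lemma}

\begin{proof}
The elements $\omega$ such that $1-\omega$ satisfies the last two conditions form an ideal. It suffices to find, for each prime $q$, an element of the ideal with $\omega(G)$ prime to $q$. By Dress \cite{dress1}, there is an idempotent $e_q\in A(G)_{(q)}$, such that $e_q(K)=1$ if $K\supset O^q(G)$, and $e_q(K)=0$ otherwise. Multiply $e_q$ by an integer prime to $q$ to clear the denominators, and further by $2$ if $q$ is odd. The result is in the ideal, unless $O^q(G)$ is a cyclic subgroup of $G_0$.

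This does not happen for $q=2$. If it happens for an odd $q$, then $G_0$ has odd index, and $G$ has no subgroup of index $2$. The Sylow $2$-subgroup of the cyclic group $O^q(G)$ is a direct factor of $G$, and must be trivial. Then $G$ is hyperelementary of odd order, contrary to our assumption.
\end{proof}

For a finite group $F$, let ${\mc W}(R,F)$ be the Witt ring of nonsingular $F$-invariant symmetric bilinear forms on free $R$-modules of finite rank. It receives a ring homomorphism from $A(F)$, by the permutation forms. For any homomorphism $\Delta\to F$, tensor product makes $L^h_d(R\Delta)$ into a ${\mc W}(R,F)$-module. Similarly, $\tilde K_0({\bb Z}\Delta)$ is a module over the Grothendieck ring $G_0({\bb Z}F)$ of lattices.

Let $J\sub A(G)$ be the ideal of elements that restrict to zero on all $2$-hyperelementary subgroups.

\begin{lemma}\label{integral}
If $\beta$ is admissible, then $\beta-1$ is nilpotent in $A(G)/(2,J)$. For any $\Gamma\to G$, the ideal $J$ annihilates $\tilde K_0({\bb Z}\Gamma)_{(2)}$ and $L^h_d({\bb Z}\Gamma)_{(2)}$.
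\end{lemma}

\begin{proof}
The ring $A(G)/J$ embeds in a product of copies of ${\bb Z}$, one for each $2$-hyperelementary $K$. So the prime ideals of $A(G)/(2,J)$ are given by the values at these $K$ mod $2$. Since $H$ is not cyclic, no such $K$ contains $H$, and $\beta(K)-1$ is even.

By Swan \cite{swan} and Dress \cite{dress2}, the identities of $G_0({\bb Z}G)_{(2)}$ and ${\mc W}({\bb Z},G)_{(2)}$ are sums of elements induced from $2$-hyperelementary subgroups. By Frobenius reciprocity, $J$ maps to zero in both rings.
\end{proof}

The next lemma is the source of the arithmetic condition in Theorem \ref{hyperbolic}.

\begin{lemma}\label{modular}
Suppose $F$ is a finite group and $\omega\in A(F)$. Suppose $\omega(\langle c\rangle)$ is even whenever $c$ has order prime to $2p$, and $c^{-1}$ is conjugate to some $c^{p^i}$. Then $\omega$ is nilpotent in ${\mc W}({\bb F}_p,F)$.
\end{lemma}

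\begin{proof}
Let $T$ be the ring of self-dual elements of $G_0({\bb F}_pF)$, modulo the elements $x+x^*$. It has an ${\bb F}_2$-basis of self-dual simple modules. Forgetting the form gives a ring homomorphism ${\mc W}({\bb F}_p,F)\to T$. We first show that its kernel has square zero.

Every Witt class is represented by a form without isotropic submodules, and such a form is an orthogonal sum of forms on simple modules. Therefore the kernel is generated by the differences $(L,b)-(L,bu)$, where $L$ is simple, and $u$ is a self-adjoint unit of the finite field $\text{End}(L)$. If $p=2$, then $u$ is the square of a self-adjoint element, and the difference is zero. If $p$ is odd, then the product of two differences is the tensor product of $(L\otimes L',b\otimes b')$ with the form $\langle1,-u,-u',uu'\rangle$ over the ring ${\bb F}_p[u]\otimes{\bb F}_p[u']$. This ring is a product of finite fields, over which a form of rank $4$ and square determinant is hyperbolic.

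It remains to show that every ring homomorphism $\lambda\colon T\to\bar{\bb F}_2$ kills $\omega$. Regard $G_0({\bb F}_pF)$ as a ring of Brauer characters. By integrality, $\lambda$ is the evaluation at a $p$-regular element $c$, modulo a prime over $2$ of a cyclotomic ring. We may replace $c$ by its part of odd order. By $\lambda(x+x^*)=0$, the evaluations at $c$ and $c^{-1}$ agree on $G_0({\bb F}_pF)$ modulo the prime.

Now $G_0({\bb F}_pF)$ is the ring of invariants of the Frobenius automorphism of $G_0(\bar{\bb F}_pF)$. Two homomorphisms to a field that agree on the invariants of a finite group differ by an element of the group. Therefore for some $i$, all characters of $F$ have congruent values at $c^{-1}$ and $c^{p^i}$. Since these elements have odd order, they are conjugate \cite[Section 11.4]{serre}. Then $\lambda(\omega)=\omega(\langle c\rangle)=0$.
\end{proof}

\section{Surgery on Fixed Sets}
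\label{surgery}

We begin with the isometric actions. Let $V_{\bb Z}$ be the sum of $16$ copies of the augmentation ideal of ${\bb Z}G$, and $V=V_{\bb Z}\otimes{\bb R}$.

\begin{lemma}\label{model}
There is an isometric $G$-action on a closed hyperbolic manifold $M$, such that $M^G\ne\emptyset$, and $T_xM\cong V\oplus{\bb R}$ as $G_x$-representations for all $x$. The same is true for a flat torus.
\end{lemma}

\begin{proof}
For the torus, take $V/V_{\bb Z}\times S^1$. For the hyperbolic manifold, take the form $|v|^2+y^2-\sqrt2z^2$ on $(V_{\bb Z}\oplus{\bb Z}^2)\otimes{\bb Z}[\sqrt2]$. Its Galois conjugate is definite. So its automorphisms preserving the upper sheet form a cocompact arithmetic lattice of simplest type, which contains $G$. Let $\pi$ be the principal congruence subgroup of level $\ell>2(\dim V+2)$.

Suppose $\gamma g$ has finite order, with $\gamma\in\pi$ and $g\in G$. Then $\text{tr}(\gamma g)-\text{tr}(g)$ is divisible by $\ell$, and both its conjugates have absolute value less than $\ell$. Therefore it is zero. This shows that $\pi$ is torsion free, and that the quotient of hyperbolic space by $\pi$ has the stated isotropy representations.
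\end{proof}

Let $E$ be the universal cover of either $M$, with the orientation preserving action of $\Gamma=\pi\rtimes G$. Finite subgroups of $\Gamma$ inject into $G$, and we use the same letters for their images. Unless otherwise stated, manifolds in this section and the next are proper cocompact $\Gamma$-manifolds. The fixed set $E^K$ of a finite subgroup is contractible, and has odd dimension $d_K=16([G:K]-1)+1$. For $K\subsetneq K'$, we have
\begin{equation}\label{gap}
d_{K'}+1\le\tfrac12(d_K+1)-7.
\end{equation}

A {\em normal map} is an equivariant map $f\colon X\to Y$ with an equivariant isomorphism $TX\oplus{\bb R}^a\cong f^*TY\oplus{\bb R}^a$, where the action on ${\bb R}^a$ is trivial. All our manifolds have normal maps to $E$, and all our cobordisms have normal maps to $E\times[0,1]$. This determines the dimensions and orientations of their fixed sets. The orientation characters are understood in all $L$-groups.

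For admissible $\beta=[A_+]-[A_-]$, let $\beta Y=(A_+\sqcup A_-)\times Y$. We make the projection $\beta Y\to Y$ into a normal map by reflecting a trivial summand over $A_-\times Y$. It has degree $\beta(K)$ on the $K$-fixed sets. The quotient $(\beta E)/\pi$ has no $G$-fixed point, and our goal is to make $\beta E$ contractible by surgery.

Let $P_1,\dots,P_t=1$ represent the conjugacy classes of subgroups of prime power order in $\Gamma$, with $|P_i|\ge|P_{i+1}|$. For $P=P_i$, write
\[
W=N_\Gamma P/P,\quad
R=\begin{cases}{\bb F}_p,&\text{if $P$ is a nontrivial $p$-group},\\{\bb Z},&\text{if }P=1.\end{cases}
\]
A map is {\em $j$-good} if it is an $R$-homology equivalence on the $P$-fixed sets, for $P=P_1,\dots,P_j$. A cobordism is {\em special} if, for every finite $K$ not of prime power order, its $K$-fixed set is an $N_\Gamma K$-equivariant product.

A normal $W$-cobordism of $X^P\to Y^P$, relative to a neighborhood of the points with isotropy larger than $P$, and free elsewhere, is composed of free handles. The normal data identify the normal bundle of $X^P$ with the pullback of that of $Y^P$. So the handles thicken to $\Gamma$-handles, which we say have {\em type $P$}. They give a special cobordism, and change $X^K$ only for $K$ subconjugate to $P$. In particular, handles of type $P_{j+1}$ preserve $j$-goodness.

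For free actions, we use homology surgery \cite[Sections 1--3]{cs}. For $R={\bb Z}$, this is Wall's theory \cite{wall}.

\begin{theorem*}[Cappell--Shaneson]
Consider degree one normal maps from compact manifolds of dimension $d\ge6$ to finite connected complexes, with fundamental group $W$, that satisfy Poincar\'e duality over $RW$.
\begin{enumerate}
\item Suppose $d$ is odd, and the map is an $RW$-homology equivalence on the boundary. Then there is an obstruction in $L^h_d(RW)$, which vanishes if and only if the map is normally cobordant, relative to the boundary, to a $2$-connected $RW$-homology equivalence.
\item Suppose a map of triads is an $RW$-homology equivalence on $\pa_0$, and the inclusion of $\pa_1$ in the target is bijective on $\pi_0$ and $\pi_1$. Then the map is normally cobordant, relative to $\pa_0$, to an $RW$-homology equivalence of triads that is $2$-connected, also on $\pa_1$.
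\end{enumerate}
\end{theorem*}

The obstruction is the class of the quadratic kernel \cite[Sections 7.3, 7.7]{ranicki2}. In this form, it is defined for any target with a map to $BW$, and is a cobordism invariant. If the degree is only a unit $\delta$ in $R$, then the theorem applies after multiplying the fundamental class of the target by $\delta$.

We extend the second part to actions with small singular sets. Below, $1$-connected means nonempty, connected and simply connected.

\begin{lemma}\label{pipi}
Suppose $f\colon(Z;\pa_0Z,\pa_1Z)\to(N;\pa_0N,\pa_1N)$ is a normal map of proper cocompact oriented $W$-manifolds of dimension $d\ge14$, whose degree is a unit in $R$. Suppose $W$ acts freely outside an invariant subcomplex $\Sigma\sub Z$, which has codimension at least $d/2+7$ in $Z$ and in its boundary. Suppose further that
\begin{enumerate}
\item $N$ and $\pa_1N$ are $1$-connected;
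\item $f$ is an $R$-homology equivalence on $\pa_0$;
\item $C(f)$ is equivalent to a finite free $RW$-complex.
\end{enumerate}
Then by free surgeries away from $\pa_0Z\cup\Sigma$, we can make $f$ an $R$-homology equivalence of triads, with $Z$ and $\pa_1Z$ being $1$-connected.
\end{lemma}

\begin{proof}
By general position, surgery below the middle dimension can be done away from $\Sigma$. So we may assume that $f$ is $\lfloor d/2\rfloor$-connected, and $\pa_1f$ is $\lfloor(d-1)/2\rfloor$-connected. Since the degree is a unit, the kernel complexes $K(Z)$ and $K(Z,\pa Z)$ are dual in the derived category of $RW$, and $K(\pa_1Z)$ is self-dual. So all three are equivalent to finite free complexes. By the connectivity and duality, these may be taken to have dimension at most $d/2+1$.

Attach finitely many free $W$-cells, first to $\pa_1Z$ and then to $Z$, to factor $f$ through an $R$-homology equivalence $N'\to N$ of triads. In each case, we kill relative homotopy groups until one stably free relative homology module remains. We make it free by adding trivial cells, and kill a basis by the Hurewicz theorem. The cells have dimension at most $d/2+4$, and can be attached outside an invariant open regular neighborhood $O$ of $\Sigma$.

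Then $Z-O\to N'-O$ is a normal map of free $W$-complexes, with the same kernels as $f$. It is the identity on $\pa_0Z-O$ and on the frontier of $O$. Give its target the image of the fundamental class. By the octahedral axiom, the target satisfies Poincar\'e duality over $RW$ if and only if the composition
\[
K(Z)\to C(Z-O)\simeq C^{d-*}(Z-O,\pa)\to K(Z,\pa Z)^{d-*}
\]
is an equivalence. By the naturality of duality for open subsets, this is the duality of kernels computed in $Z$, and is an equivalence. The same applies to $\pa_1$.

By general position, $N'-O$ and $\pa_1N'-O$ are $1$-connected. So we may apply the second part of the theorem above to the quotient by $W$, and then put $O$ back.
\end{proof}

For the rest of the section, we fix $0\le j<t$, and $W,R$ refer to $P=P_{j+1}$. Let $f\colon X\to Y$ be a $j$-good normal map between manifolds without boundary, or between special cobordisms. Then $f^P$ satisfies (S) for $\Delta=W$. It also satisfies (E). For $K\supsetneq P$ of prime power order, this follows from goodness. For the other $K$, both Euler characteristics vanish, because $d_K$ is odd. By Lemma \ref{swan}, we get
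\[
\kappa(f):=\kappa(f^P)\in\Sw,\quad\text{and }\kappa(f)=0\text{ if }P\ne1.
\]

Suppose $P=1$, $X$ has no boundary, and $X^Q,Y^Q$ are $1$-connected for a nontrivial $q$-subgroup $Q$. Attach $r$ trivial $3$-handles of type $Q$ to $X\times[0,1]$, and then $r$ $4$-handles according to a matrix $a$ over ${\bb Z}[N_\Gamma Q/Q]$ that is invertible mod $q$. This normal cobordism realizes the Swan complex of $a$. It is an ${\bb F}_q$-homology cobordism on the fixed sets of all $q$-subgroups, and therefore preserves $j$-goodness. Handles of indices $4$ and $5$ give the opposite class. We call these {\em Swan handles}. By Lemma \ref{swan}, if the connectivity holds for all $Q$, then they realize every element of $\Sw$.

\begin{definition*}
A {\em domain} in $Y^P$ is a closed $W$-invariant codimension $0$ submanifold $D$, in which every point has isotropy exactly $P$. It is {\em full} if $D$, $\pa D$ and $Y^P-D$ are $1$-connected. A map $f\colon X\to Y$ is {\em concentrated} over $D$ if $f^P$ is transverse to $\pa D$, and is an $R$-homology equivalence over the closure of $Y^P-D$.
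\end{definition*}

A regular neighborhood of a suitable invariant $2$-complex is a full domain in $E^P$. All normal maps below have degrees on the $P$-fixed sets that are units in $R$. If $f$ is concentrated over $D$, then $f^P$ is a free surgery problem over $D$, and by duality is a homology equivalence over $\pa D$. Denote its obstruction by
\[
\sigma(f)\in L^h_{d_P}(RW).
\]
Suppose $f$ is $j$-good and $D$ is full. Then handles of type $P$ achieve the following.
\begin{itemize}
\item[(C1)] If $\kappa(f)=0$, we can make $f$ concentrated over $D$, with the preimage of $D$ being full.
\item[(C2)] If $f$ is concentrated over $D$ with full preimage, and $\sigma(f)=0$, we can make $f$ $(j+1)$-good, with $X^P$ being $1$-connected.
\end{itemize}
For (C1), we apply Lemma \ref{pipi} over the closure of $Y^P-D$, with $\pa_1=\pa D$, and then do surgery in dimensions $0$ and $1$ over $D$. The lemma applies by \eqref{gap}, and because the mapping cone over $(D,\pa D)$ is free. The statement (C2) is the first part of the theorem of Cappell and Shaneson.

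The next lemma moves a partial solution across a cobordism of targets, in the manner of \cite[Chapter 9]{wall}.

\begin{lemma}\label{transport}
Suppose $N$ is a special cobordism from $Y_0$ to $Y_1$, and $Y_1^{P_i}$ is $1$-connected for $i\le j+1$. Suppose $\beta Y_0\to Y_0$ is specially cobordant to a $j$-good map $f_0$. Then $\beta Y_1\to Y_1$ is specially cobordant to a $j$-good map $f_1\colon X_1\to Y_1$, such that $\kappa(f_1)=\kappa(f_0)$, and $X_1^{P_i}$ is $1$-connected for $i\le j+1$.

Moreover, suppose $f_0$ is concentrated over $D_0$, and $D_1\sub Y_1^P$ is a full domain. Then we may take $f_1$ concentrated over $D_1$, with full preimage, and with $\sigma(f_1)=\sigma(f_0)$.
\end{lemma}

\begin{proof}
By surgery on $N\to E\times[0,1]$ in dimensions $0$ and $1$, we may assume $N^{P_i}$ is $1$-connected for $i\le j+1$. Glue the given cobordism over $Y_0$ to $\beta N\to N$. We get a normal map $F\colon Z\to N$ of special cobordisms, which is $f_0$ at one end. Call the other end $f_1$.

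Apply Lemma \ref{pipi} to $F^{P_i}$ for $i=1,\dots,j$ in turn, with $\pa_1N=Y_1$. Its third hypothesis holds, because $P_i\ne1$, and $F$ is $(i-1)$-good at that moment. This makes $F$ and $f_1$ $j$-good, and changes $f_1$ by a special cobordism. If $P\ne1$, all the finiteness obstructions vanish. If $P=1$, attach Swan handles at the end $f_1$ to get $\kappa(F)=\kappa(f_0)$. The kernel of $F$ relative to $f_1$ is dual to the kernel relative to $f_0$. Therefore $\kappa(f_1)=\kappa(F)=\kappa(f_0)$. Low dimensional handles of type $P$ make $X_1^P$ $1$-connected, and do not change $\kappa$.

If $f_0$ is concentrated, then these obstructions are zero. By (C1), we may assume $f_1$ is concentrated over $D_1$ with full preimage. Let $D\sub N^P$ be obtained from collars on $D_0$ and $D_1$ by adding embedded free $1$-handles and $2$-handles, away from the points with larger isotropy, so that $D$ is $1$-connected. By general position, its frontier and its complement are also $1$-connected. Make $F^P$ transverse to the frontier, and apply Lemma \ref{pipi} over the complement, with the frontier as $\pa_1$. Over $D$, we then get a cobordism between the two free surgery problems, which is an $R$-homology equivalence over the frontier. Therefore $\sigma(f_1)=\sigma(f_0)$.
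\end{proof}

We call $f\colon X\to E$ a {\em $j$-solution} for $\beta$ if it is $j$-good, it is specially cobordant to $\beta E\to E$, and $X^{P_i}$ is $1$-connected for $i\le j$. The term also makes sense for $j=t$.

\begin{lemma}\label{square}
Suppose $f$ is a $j$-solution for $\beta$. Then there is a $j$-solution $f'$ for $\beta^2$, such that
\[
\kappa(f')=(1+[A_+]+[A_-])\kappa(f).
\]
If $f$ is concentrated over a full domain $D$ with full preimage, then we may assume the same for $f'$, and
\[
\sigma(f')=(\beta^P+\langle\delta\rangle)\sigma(f),\quad\delta=\beta(P).
\]
Here $\langle\delta\rangle$ is the form of rank one with value $\delta$.
\end{lemma}

\begin{proof}
We may assume $X^P$ is $1$-connected. Apply Lemma \ref{transport} to the special cobordism from $Y_0=\beta E$ to $Y_1=X$, and to $f_0=\beta f\colon\beta X\to\beta E$. The map $f_0$ is $j$-good, and is specially cobordant to $\beta Y_0\to Y_0$, after exchanging the two factors $\beta$. We get $f_1\colon X_1\to X$. Then $f'=ff_1$ is $j$-good, and is specially cobordant to $\beta X\to E$, and hence to $\beta^2E\to E$. The first formula follows from $\kappa(f')=\kappa(f)+\kappa(f_1)$ and $\kappa(f_1)=\kappa(\beta f)$.

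In the concentrated case, take $D_1$ to be the preimage of $D$. Then $f'$ is concentrated over $D$, and $\sigma(f_1)=\sigma(\beta f)=\beta^P\sigma(f)$. It remains to prove
\[
\sigma(ff_1)=\sigma(f_1)+\langle\delta\rangle\sigma(f).
\]
This is a version of Ranicki's composition formula \cite{ranicki1}. We give the argument, because the degree need not be one.

Restrict all maps to the free parts over $D$. Let $f^!\colon\Sigma^\infty D/\pa D\to\Sigma^\infty D_1/\pa D_1$ be the stable equivariant Umkehr map, and let $e$ be the projection to its algebraic mapping cone. The quadratic kernel of $f$ is this cone, with the structure $e_\%\psi_{f^!}[D]$. The quadratic construction $\psi$ vanishes for unstable maps, and satisfies $\psi_{uv}=u_\%\psi_v+\psi_uv_*$.

Since $\delta$ is a unit, $(e_1,ef_1)$ identifies the kernel of $ff_1$ with the sum of the kernels of $f_1$ and $f$. The summands are orthogonal by $e_1f_1^!=0$. So it suffices to project $\psi_{f_1^!f^!}[D]$ to each. The first projection is $e_{1\%}\psi_{f_1^!}[D_1]$, again by $e_1f_1^!=0$. For the second, note that $f_1f_1^!$ depends only on the normal cobordism class of $f_1$. It is therefore the stable map $b$ given by transfer followed by projection, for the signed covering $\beta^P\times D_1\to D_1$. The covering is pulled back from $D$, so that $bf^!=f^!b$. By $ef^!=0$, the second projection is
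\[
e_\%\psi_{bf^!}[D]=e_\%\psi_{f^!b}[D]=e_\%\psi_{f^!}b_*[D]=\delta\,e_\%\psi_{f^!}[D].\qedhere
\]
\end{proof}

\section{Actions without Fixed Points}
\label{empty}

The iteration of Lemma \ref{square} will kill $2$-primary torsion. The remaining obstruction is a signature. For a manifold $Y$ without boundary, $C_*(Y;{\bb Q})$ is a projective Poincar\'e complex over ${\bb Q}\Gamma$. Its class $\sigma^*(Y)\in L^p_{d}({\bb Q}\Gamma)$, $d=\dim E$, is an invariant of oriented cobordism.

\begin{lemma}\label{signature}
If $\beta$ is admissible, then $(\beta-1)\sigma^*(E)$ is killed by a power of $2$.
\end{lemma}

\begin{proof}
The element $(\beta-1)[G/G_0]$ vanishes at all cyclic subgroups. Its permutation form therefore has zero $G$-signature, and is $2$-primary torsion in ${\mc W}({\bb Z},G)$ by \cite{dress2}. This proves the lemma for $G_0=G$. For $G_0\ne G$, it suffices to show $[G/G_0]\sigma^*(E)=2\sigma^*(E)$.

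Let ${\bb R}_-$ be the sign representation of $G/G_0$. Over the points of $M$ with isotropy $K$, the $1$-jets of equivariant maps $M\to{\bb R}_-$ form a vector bundle. Its rank is $d_K+1$ if $K\sub G_0$, and $16[G:K]$ otherwise. Both ranks exceed $d_K$. Therefore a generic equivariant map has $0$ as a regular value. It cuts $E$ along an invariant hypersurface $E_0$ into halves $E_\pm$, which are exchanged by the elements of $\Gamma$ of sign $-1$.

Join two copies of $E\times[0,1]$ by the band $E_0\times[-1,1]\times[0,1]$. We attach its ends to the tubular neighborhoods of $E_0$, by the identity at one end, and by the reflection of $[-1,1]$ at the other. This is an oriented equivariant cobordism from $E\sqcup E$. In its other boundary, the half $E_+$ of each copy is glued to the half $E_-$ of the other copy. So this boundary is $G/G_0\times E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyperbolic}]
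We show by induction that for each $j\le t$, some admissible $\beta$ has a $j$-solution. For $j=0$, this is Lemma \ref{exist}. Let $f$ be a $j$-solution for $\beta$, and $P=P_{j+1}$.

First, suppose $P$ is a nontrivial $p$-group. By (C1), we may assume $f$ is concentrated over a full domain, with full preimage. We claim that
\begin{equation}\label{nil}
(\beta^P-1)^s\sigma(f)=0\quad\text{for large }s.
\end{equation}
We verify the hypothesis of Lemma \ref{modular} for $F=N_GP/P$ and $\omega=\beta^P-1$. Let $c\in F$ have order $n$ prime to $2p$, with $c^{-1}$ conjugate to $c^{p^i}$. Let $K\sub G$ be the preimage of $\langle c\rangle$. If $\omega(\langle c\rangle)=\beta(K)-1$ is odd, then $K\supset H$. Since $K/H$ is a $2$-group, $H$ maps onto $\langle c\rangle$, and has type $(p,n)$. The conjugacy then says that $-1$ is in the subgroup generated by $p$ and the image of $G$. This contradicts the hypothesis of the theorem, and proves \eqref{nil}.

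After applying Lemma \ref{square} $r$ times, the obstruction becomes
\[
\prod_{i=0}^{r-1}\bigl((\beta^P)^{2^i}+\langle\delta^{2^i}\rangle\bigr)\sigma(f).
\]
Each factor is in the ideal generated by $\beta^P-1$ and the even rank forms in the Witt ring of ${\bb F}_p$. The product of two such forms is zero. By \eqref{nil}, the obstruction vanishes for large $r$. Then (C2) gives a $(j+1)$-solution.

Next, suppose $P=1$. Since $d=\dim E$ is odd, duality gives $\overline{\kappa(f)}=-\kappa(f)$. So $\kappa(f)$ has a class in
\[
\{x\in\Sw\colon\bar x=-x\}/\{y-\bar y\colon y\in\Sw\}.
\]
This $A(G)$-module is killed by $2$, and also by $J$, according to Lemma \ref{integral}. Lemma \ref{square} multiplies the class by $1+\beta$. By Lemma \ref{integral}, the class becomes zero after several applications. Swan handles of class $y$ change $\kappa(f)$ by $\pm(y-\bar y)$. So we may arrange $\kappa(f)=0$, and by (C1), we may assume $f$ is concentrated over a full domain, with full preimage.

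The image of $\sigma(f)$ in $L^p_d({\bb Q}\Gamma)$ is $\sigma^*(X)-\sigma^*(E)=(\beta-1)\sigma^*(E)$. The map $L^h_d({\bb Z}\Gamma)\to L^p_d({\bb Q}\Gamma)$ becomes an isomorphism after inverting $2$ \cite[Sections 1.10, 3.6]{ranicki2}. By Lemma \ref{signature}, $\sigma(f)$ is killed by a power of $2$. By Lemma \ref{integral}, it is then killed by a power of the ideal $(2,\beta-1)$. This ideal contains all the factors $\beta^{2^i}+1$. Therefore further applications of Lemma \ref{square} make $\sigma(f)=0$, and (C2) completes the induction.

For a $t$-solution $f\colon X\to E$, the manifold $X$ is contractible. Since $X$ is specially cobordant to $\beta E$, no isotropy group of $X$ maps onto $G$. So $X/\pi\to M$ is a locally standard pseudo-equivalence from a closed manifold without fixed points.

It remains to identify the smooth manifold. By Farrell and Jones \cite{fj}, the map is homotopic to a homeomorphism. The resulting smooth structure on $M$ is classified by a map $M\to TOP/O$, where $TOP/O$ is simply connected and has finite homotopy groups \cite{ks}. The group $\pi$ is good in the sense of Serre. This is clear for the torus. The hyperbolic lattice is virtually compact special \cite{hw}, and such groups are good \cite{schreve}. So each cohomology class of a finite cover of $M$, with finite coefficients and positive degree, vanishes in a further finite cover. As in J. Davis's appendix to \cite{fks}, obstruction theory then makes $M\to TOP/O$ null-homotopic on a finite cover $E/\pi'$. We may take $\pi'$ normal in $\Gamma$.

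The subgroup $G\sub\Gamma$ acts on $X/\pi'$ without fixed points, because this manifold maps equivariantly to $X/\pi$. It acts on $E/\pi'$ by isometries, with a fixed point. The pseudo-equivalence $X/\pi'\to E/\pi'$ is homotopic to a diffeomorphism, which we use to put both actions on $E/\pi'$.
\end{proof}

\section{Locally Standard Actions}
\label{standard}

We prove Theorem \ref{classify}. Clearly (1) implies (2).

\begin{proof}[Proof that {\rm (3)} implies {\rm (1)}]
We may assume $f\colon X\to M$ is smooth. Fix $x\in M^G$. For a subgroup $K$, let $M_K$ be the component of $M^K$ containing $x$, and let $X_K=X^K\cap f^{-1}(M_K)$. Since $f$ is locally standard, $X_K$ has the dimension of $M_K$. So $X_K\to M_K$ has a degree $\deg_K$ mod $2$.

If $|G|$ is odd, we may pass to the orientation cover, and assume $f$ is a degree one map of oriented manifolds. We then get an integer $\deg_K$ as follows. Orient $M_K$. At $y\in X_K$, transport the orientation by a $K$-isomorphism $T_yX\to T_{f(y)}M$, and multiply by the sign of this isomorphism. The result is independent of the isomorphism, because the nontrivial real irreducible representations of $K$ have complex type.

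Suppose $K$ is normal of prime index $q$ in $K'$, and either $q=2$ or $|G|$ is odd. Then
\begin{equation}\label{degree}
\deg_K=\deg_{K'}\text{ mod }q.
\end{equation}
Indeed, $\deg_K$ is the image of $1$ under the Gysin map in the mod $q$ Borel cohomology of $K'/K$. By the localization theorem, it is the sum of the degrees of the components of $X_{K'}$, each weighted by the ratio of the Euler classes of the normal representations in $M_K$ and $X_K$. These representations are isomorphic, compatibly with the orientations. So the weights are $1$.

If $H$ satisfies one of the conditions in (3), then Theorem \ref{cartan} applies to the group $H$, and $\deg_H$ is odd. Since $G/H$ is a $2$-group, \eqref{degree} shows that $\deg_G$ is odd.

Now let $G$ have odd order, with a cyclic normal subgroup $C=\langle c\rangle$ of $q$-power index. By \cite{rw}, $f$ carries the class of the equivariant signature operator of $X$ to that of $M$ in $K^G_*(M)\otimes{\bb Q}$. Localize at $c$, and apply the $G$-signature formula. In the top homology of $M_C$, we get $\nu\deg_C=\nu$. Here $\nu$ is a nonzero constant times the product of $\cot(\theta/2)$ over the nonzero rotation angles of $c$ on $T_xM$. Since $c$ has odd order, $\nu\ne0$. Therefore $\deg_C=1$, and \eqref{degree} gives $\deg_G=1$ mod $q$.

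In both cases, $X^G\ne\emptyset$.
\end{proof}

\begin{proof}[Proof that {\rm (2)} implies {\rm (3)}]
If $X\to M$ is a counterexample to (2) for a subgroup $K$, then $\text{Map}_K(G,X)\to\text{Map}_K(G,M)$ is a counterexample for $G$. Its $G$-fixed sets are $X^K$ and $M^K$, and its isotropy representations are sums of induced ones, so that it is still locally standard.

Suppose (3) fails. If $H$ is not hyperelementary of odd order, then Theorem \ref{hyperbolic} applies to the subgroup $H$. Otherwise $G\ne H$, and by passing to a subgroup, we may assume $H=G_0$ has index $2$.

We follow the proof of Theorem \ref{hyperbolic} for the torus. The hypothesis on $-1$ was used only for \eqref{nil}. That argument still works, unless $H$ has type $(p,n)$, and $P$ maps onto its Sylow $p$-subgroup. In this case $p$ is odd, and does not divide $|G/P|$. Since $-1$ is not a power of $p$ mod $n$, Lemma \ref{modular} applies to the restriction of $\beta^P-1$ to $H/P$. So it suffices to prove $B\sigma(f)=0$ for every $B$ in the kernel of
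\[
{\mc W}({\bb F}_p,G/P)\to{\mc W}({\bb F}_p,H/P).
\]

The finite subgroups of $W$ have order prime to $p$. Therefore the $P$-fixed sets of our manifolds and special cobordisms have projective chain complexes over ${\bb F}_pW$. Their classes in $\tilde K_0$ vanish, since the fixed sets of nontrivial subgroups of $W$ have zero Euler characteristic in the sense of (E). So we have symmetric signatures $\sigma^*$ in $L^h_{d_P}({\bb F}_pW)$, and
\[
\sigma(f)=\sigma^*(X^P)-\langle\delta\rangle\sigma^*(E^P)=(\beta^P-\langle\delta\rangle)\sigma^*(E^P).
\]
For the torus, $E^P=Y\times{\bb R}$ and $W=W'\times{\bb Z}$, where $Y$ is an affine subspace of $V$. Product with a circle defines a homomorphism $L^p_{d_P-1}({\bb F}_pW')\to L^h_{d_P}({\bb F}_pW)$. It is therefore enough to find a projective null-cobordism of $B\otimes C(Y)$.

Represent $B$ by a form without isotropic $G$-submodules. It has an $H$-invariant Lagrangian $L$. For $g\in G-H$, the intersection $L\cap gL$ is an isotropic $G$-submodule, and must be zero. So $B=L\oplus gL$, and $L^*\cong gL$. As in the proof of Lemma \ref{signature}, a generic equivariant map $V/V_{\bb Z}\to{\bb R}_-$ cuts $Y$ into halves $Y_\pm$. Consider the $W'$-equivariant projection
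\[
B\otimes C(Y)\to\bigl(L\otimes C(Y,Y_+)\bigr)\oplus\bigl(gL\otimes C(Y,Y_-)\bigr).
\]
It sends the symmetric structure to zero, because $L$ and $gL$ are isotropic, and each simplex lies in $Y_+$ or $Y_-$. Its kernel is $(L\otimes C(Y_+))\oplus(gL\otimes C(Y_-))$, which is dual to its target by Lefschetz duality. So the projection is a null-cobordism. This proves \eqref{nil} in the remaining case, and the construction gives a counterexample to (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{cs}
S.~Cappell, J.~Shaneson.
\newblock The codimension two placement problem and homology equivalent manifolds.
\newblock {\em Ann. of Math.}, 99:277-348, 1974.

\bibitem{cwy}
S.~Cappell, S.~Weinberger, M.~Yan.
\newblock Fixed point sets and the fundamental group II: Euler characteristics.
\newblock arXiv:2010.14988.

\bibitem{first}
S.~Cappell, S.~Weinberger, M.~Yan.
\newblock Solution to Question 7.
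\newblock Appendix B.7 in M.~Abouzaid et al., {\em First Proof}, arXiv:2602.05192.

\bibitem{cp}
G.~Carlsson, E.~Pedersen.
\newblock Controlled algebra and the Novikov conjectures for $K$- and $L$-theory.
\newblock {\em Topology}, 34:731-758, 1995.

\bibitem{cf}
P.~Conner, E.~Floyd.
\newblock On the construction of periodic maps without fixed points.
\newblock {\em Proc. Amer. Math. Soc.}, 10:354-360, 1959.

\bibitem{dp}
K.~H.~Dovermann, T.~Petrie.
\newblock An induction theorem for equivariant surgery ($G$ surgery III).
\newblock {\em Amer. J. Math.}, 105:1369-1403, 1983.

\bibitem{dress1}
A.~Dress.
\newblock A characterisation of solvable groups.
\newblock {\em Math. Z.}, 110:213-217, 1969.

\bibitem{dress2}
A.~Dress.
\newblock Induction and structure theorems for orthogonal representations of finite groups.
\newblock {\em Ann. of Math.}, 102:291-325, 1975.

\bibitem{fj}
F.~T.~Farrell, L.~Jones.
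\newblock Topological rigidity for compact non-positively curved manifolds.
\newblock {\em Proc. Sympos. Pure Math.}, 54(3):229-274, 1993.

\bibitem{fks}
D.~Fisher, B.~Kalinin, R.~Spatzier.
\newblock Global rigidity of higher rank Anosov actions on tori and nilmanifolds, with an appendix by J.~Davis.
\newblock {\em J. Amer. Math. Soc.}, 26:167-198, 2013.

\bibitem{hw}
F.~Haglund, D.~Wise.
\newblock A combination theorem for special cube complexes.
\newblock {\em Ann. of Math.}, 176:1427-1482, 2012.

\bibitem{ks}
R.~Kirby, L.~Siebenmann.
\newblock Foundational Essays on Topological Manifolds, Smoothings, and Triangulations.
\newblock Princeton University Press, 1977.

\bibitem{lm}
E.~Laitinen, M.~Morimoto.
\newblock Finite groups with smooth one fixed point actions on spheres.
\newblock {\em Forum Math.}, 10:479-520, 1998.

\bibitem{oliver}
R.~Oliver.
\newblock Fixed-point sets of group actions on finite acyclic complexes.
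\newblock {\em Comment. Math. Helv.}, 50:155-177, 1975.

\bibitem{op}
R.~Oliver, T.~Petrie.
\newblock $G$-CW-surgery and $K_0({\bb Z}G)$.
\newblock {\em Math. Z.}, 179:11-42, 1982.

\bibitem{pp}
K.~Pawa{\l}owski, J.~Pulikowski.
\newblock Fixed point sets of smooth $G$-manifolds pseudo-equivalent to a $G$-template.
\newblock arXiv:2207.07404.

\bibitem{pw}
E.~Pedersen, C.~Weibel.
\newblock $K$-theory homology of spaces.
\newblock LNM 1370, 346-361, 1989.

\bibitem{ranicki1}
A.~Ranicki.
\newblock The algebraic theory of surgery II. Applications to topology.
\newblock {\em Proc. London Math. Soc.}, 40:193-283, 1980.

\bibitem{ranicki2}
A.~Ranicki.
\newblock Exact Sequences in the Algebraic Theory of Surgery.
\newblock Princeton University Press, 1981.

\bibitem{rw}
J.~Rosenberg, S.~Weinberger.
\newblock An equivariant Novikov conjecture.
\newblock {\em $K$-Theory}, 4:29-53, 1990.

\bibitem{schreve}
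K.~Schreve.
\newblock The strong Atiyah conjecture for virtually cocompact special groups.
\newblock {\em Math. Ann.}, 359:629-636, 2014.

\bibitem{serre}
J.-P.~Serre.
\newblock Linear Representations of Finite Groups.
\newblock Springer-Verlag, 1977.

\bibitem{swan}
R.~Swan.
\newblock Induced representations and projective modules.
\newblock {\em Ann. of Math.}, 71:552-578, 1960.

\bibitem{wall}
C.~T.~C.~Wall.
\newblock Surgery on Compact Manifolds.
\newblock Academic Press, 1970.

\bibitem{we}
S.~Weinberger.
\newblock A fixed point theorem for periodic maps on locally symmetric manifolds.
\newblock {\em St. Petersburg Math. J.}, 29(1):43-50, 2018.

\end{thebibliography}
\end{document}
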